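\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{ConeCon}{Cone Conjecture}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PS}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Nonvanishing for real divisors and the Cone Conjecture}
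\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a nonvanishing theorem for nef real divisors on Calabi-Yau varieties without fibrations. We deduce Morrison's Cone Conjecture, in every dimension, for minimal Calabi-Yau varieties with finitely many non-big prime divisors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{Calabi-Yau variety} is here a complex projective variety $X$ with canonical singularities and $K_X\equiv0$. It is \emph{minimal} if it is $\Q$-factorial and terminal; smooth ones are examples.

Lazi\'c and Peternell \cite{LP} reduced Generalised Abundance to the Minimal Model Program and to the Semiampleness Conjecture for nef line bundles on Calabi-Yau pairs. Recent preprints prove both log abundance and Generalised Abundance \cite{OAI1,OAI2}. This settles the rational points of the nef cone. The irrational points behave differently: as noted in \cite[\S6]{LP}, they need not be semiample even on a K3 surface. Their expected behaviour is part of a conjecture of Morrison and Kawamata \cite{Mor,Kaw97}.

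\begin{ConeCon}
Let $X$ be a minimal Calabi-Yau variety. Then $\Aut(X)$ acts on the cone of nef effective classes with a rational polyhedral fundamental domain.
\end{ConeCon}

In particular, an irrational extremal ray of $\Nef(X)$ should force $\Aut(X)$ to be infinite. The conjecture is known for surfaces \cite{Tot}, abelian varieties \cite{PS}, hyperk\"ahler manifolds with $b_2\geq5$ \cite{AV} and rationally connected Calabi-Yau pairs \cite{RC}. In Picard number two it holds if one knows that the automorphism group is infinite \cite{LP13}. On a general Calabi-Yau manifold there is no Torelli theorem with which to produce automorphisms.

\medskip
\noindent{\sc The content of the paper.}
We produce automorphisms from a nonvanishing theorem for real divisors.

\begin{thmA}\label{A}
Let $X$ be a minimal Calabi-Yau variety of dimension $n\geq3$ with only finitely many non-big prime divisors. Then the Cone Conjecture holds for $X$. Moreover, for every nef class $D\in N^1(X)_\R$ which is not big, there are $h_j\in\Aut(X)$ with $h_j^*D\to0$.
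\end{thmA}

Nothing is assumed on the Picard number, the Chern classes or the flops of $X$. Call $X$ \emph{non-fibred} if every effective divisor on $X$ has Iitaka dimension $0$ or $n$. The varieties in Theorem \ref{A} are non-fibred. For $L$ ample, put
$$\deg_LN=\frac{N\cdot L^{n-1}}{(L^n)^{(n-1)/n}}.$$
As in \cite{LP}, a divisor is \emph{num-effective} if its class lies in the effective cone.

\begin{thmA}\label{B}
Let $X$ be a non-fibred minimal Calabi-Yau variety of dimension $n\geq3$. Let $A$ be ample, and let $D$ be a nef $\R$-divisor of numerical dimension $0<\nu<n$. Then there is a constant $C$ such that for every $t\in(0,1]$ there is a num-effective integral Weil divisor $N_t$ with
$$\deg_{D+tA}N_t\leq C\qquad\text{and}\qquad N_t\cdot D^\nu\cdot A^{n-\nu-1}>0.$$
\end{thmA}

The second condition forces infinitely many different classes $N_t$ to occur.

\begin{corA}\label{C}
Let $X$ be as in Theorem \ref{A}.
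\begin{enumerate}
\item[(i)] $X$ has finitely many contractions up to automorphisms. If $\Aut(X)$ is finite, then $\Nef(X)$ is rational polyhedral and every nef $\R$-divisor is numerically semiample.
\item[(ii)] If $X$ is smooth, every nef class $D\in N^1(X)_\R$ which is not big contains exactly one closed positive current. Ricci-flat K\"ahler forms whose classes tend to $D$ converge weakly to it.
\end{enumerate}
\end{corA}

\medskip
\noindent{\sc Comments on the proof.}
Suppose that Theorem \ref{B} fails, and scale $D+tA$ to a class $L$ of volume one. We show that $c_2\cdot L^{n-2}$, computed on a logarithmic model, stays away from $0$ and $\infty$. Thus a polynomial is comparable to a fractional power of the volume polynomial. Comparing orders of vanishing gives $n=2\nu$, and it controls the intersection form on the smallest rational subspace containing $D$. Minkowski's theorem in that subspace then yields the missing divisor.

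The lower bound on $c_2$ adapts the argument on $X\times X$ from the proof of canonical nonvanishing in \cite{OAI1}; its formulation with Wronskians is due to Cao and P\u aun \cite{CP26}. The fibrations of Section \ref{s:jets} come from the method of \cite{EKL,Nkm,HK}, in the language of \cite{AI}. Lemma \ref{lefschetz} is an asymptotic form of the Grothendieck--Lefschetz argument. Playing $c_2$ against the intersection form goes back to Wilson's work on threefolds. The proof of Corollary \ref{C}(ii) follows the dynamical idea of \cite{SSV}.

\medskip
\noindent{\sc Final remarks.}
These results fall short of the full conjecture. We do not treat fibred varieties or the movable cone. If $X$ is non-fibred but has infinitely many non-big prime divisors, then Theorem \ref{B} applies, but we cannot show that $N_t$ may be chosen big. The proofs depend on the preprints \cite{OAI1,Has26,Ser}, through the statements in \S\ref{ss:inputs}.

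\section{Preliminaries}

We write $M\leq L$ if $L-M$ is pseudoeffective. For $L$ big, put
$$\|M\|_L=\min\{s\geq0\mid \pm M\leq sL\}.$$
The symbols $\lesssim$ and $\asymp$ denote inequalities up to positive constants. We often use Siu's inequality: if $L$ and $M$ are nef and $L$ is big, then
\begin{equation}\label{siu}
M\leq n\,\frac{M\cdot L^{n-1}}{L^n}\,L.
\end{equation}
For a big $\Q$-divisor $H$, let $\varepsilon(H)$ be its moving Seshadri constant at a very general point. Let $\tau(H)$ be the supremum of the multiplicities at that point of effective $\Q$-divisors $\Q$-linearly equivalent to $H$. Then $\varepsilon(H)\leq\vol(H)^{1/n}\leq\tau(H)$. Multiples $m$ are always large and divisible, and tensor operations on singular varieties are reflexive.

\subsection{Models and boundedness}\label{ss:inputs}

We use \cite{BCHM} freely, together with the following results.
\begin{enumerate}
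\item[(M1)] Projective klt $\Q$-pairs with pseudoeffective log canonical class have good minimal models. This follows from log abundance and nonvanishing \cite{OAI1}, together with \cite{Has18}.
\item[(M2)] Every MMP of a projective klt pair with big boundary terminates \cite{Has26}.
\item[(M3)] If $N$ is a big integral divisor on a Calabi-Yau $n$-fold, then $|m_0N|$ is birational for some $m_0=m_0(n)$. Calabi-Yau $n$-folds polarised by ample integral Weil divisors of bounded volume form a bounded family \cite{Bir}.
\item[(M4)] A minimal Calabi-Yau variety has, up to isomorphism, finitely many minimal models with a polarisation of bounded degree. On each, the ample Cartier classes of bounded volume form finitely many orbits under automorphisms \cite{Ser}.
\end{enumerate}

\begin{lem}\label{bounded}
On a minimal Calabi-Yau variety $X$, the classes of big movable integral divisors of bounded volume form finitely many $\Bir(X)$-orbits.
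\end{lem}

\begin{proof}
Their ample models are bounded by (M3). Stratify the base of the family and take terminalisations in families. Each such divisor $N$ then has bounded degree with respect to a bounded polarisation on some minimal model of $X$. Now apply (M4).
\end{proof}

\begin{lem}\label{foliation}
Let $\cF$ be the foliation of a rational fibration on a $\Q$-factorial Calabi-Yau variety $W$, with general fibre $F$. Then $\kappa(K_\cF)\geq\kappa(F)\geq0$. If $W$ is birational to a non-fibred minimal Calabi-Yau variety and $0<\dim F<\dim W$, then $K_\cF\not\equiv0$.
\end{lem}

\begin{proof}
The fibre is not uniruled, so it has a good model by (M1). Take a weakly semistable reduction $W'\to B'$ \cite{AK}, with generically finite morphism $\psi\colon W'\to W$. Over codimension one points, $\psi$ ramifies only along $\cF$-invariant divisors. Hence $K_{W'/B'}-\psi^*K_\cF$ is $\psi$-exceptional. By \cite[Theorem 1.1]{Kaw85} we have $\kappa(K_{W'/B'})\geq\kappa(F)$, which gives the first claim.

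In the second situation, the pullback of an ample divisor on the base is big on the minimal model. On a resolution it therefore becomes big after adding a multiple of the canonical divisor. So $F$ is of general type, and $\kappa(K_\cF)>0$.
\end{proof}

\subsection{Tensors}\label{ss:tensors}

A Calabi-Yau variety has a quasi-\'etale cover which is a product of an abelian variety and of \emph{irreducible} factors. These have trivial canonical class, irregularity zero, and holonomy $\mathrm{SU}$ or $\mathrm{Sp}$ for the singular Ricci-flat metric. Holomorphic tensors on their smooth loci are parallel \cite{GGK,HP}. The tangent bundle of the smooth locus of an irreducible factor has no holomorphic connection. Otherwise its orbifold $c_2$ would vanish, and the factor would be a torus quotient \cite{LT}.

Let $W$ be a $\Q$-factorial Calabi-Yau variety. A \emph{test curve} is a very general complete intersection curve of large degree on the ample model of a big $\Q$-divisor. It lies in $W_{\rm reg}$. By the theorems of Miyaoka and Mehta--Ramanathan, $T_W$ is semistable of degree zero on it. By the orthogonality estimate of \cite{BDPP}, a divisor is pseudoeffective if it is nonnegative on all test curves. In particular, if a tensor bundle twisted by $M$ has a nonzero section, then $M\geq0$.

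\begin{lem}\label{count}
Let $L$ be an ample $\Q$-divisor on a normal projective $n$-fold. Let $\cV$ be reflexive, with $\mu_{\max}(\cV)\leq\mu L^n$ for some $\mu\geq0$. Then every subsheaf $\cG\subseteq\cV^{\otimes k}$ satisfies
$$h^0(\cG(mL))\leq\rk\cG\cdot\Big(\frac{L^n}{n!}(m+k\mu)_+^n+O\big((|m|+k)^{n-1}\big)\Big),$$
where the error does not depend on $\cG$.
\end{lem}

\begin{proof}
Filter the sections by their orders along a flag of members of $|k_0L|$ which ends with a Mehta--Ramanathan curve $C$. If the orders add up to $j$, the leading terms lie in a subsheaf of $\cV^{\otimes k}((m-jk_0)L)|_C$ of rank at most $\rk\cG$. On a curve, a bundle has at most $\rk\cdot(\mu_{\max}+1)$ sections, and none if $\mu_{\max}<0$. Sum over all orders.
\end{proof}

By passing to the ample model, we may apply this to tensor bundles and big divisors $L$ on $W$, with $\mu=0$ and with $\vol(L)$ in place of $L^n$.

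\section{Fibrations from jets}\label{s:jets}

In this section, constants depend only on the dimension.

\begin{lem}\label{gap}
Let $H$ be a big $\Q$-divisor on a smooth projective $n$-fold $Z$, and put $\tau=\tau(H)$. Then either $\varepsilon(H)\asymp\tau$, or there is a rational fibration with very general fibre $F$ of codimension $0<i<n$ and with foliation $\cF$ such that:
\begin{enumerate}
\item[(a)] some effective $\Q$-divisor equivalent to $H$ has multiplicity $\gtrsim\tau$ along $F$;
\item[(b)] there is a nef Fujita approximation $H'$ of $H$ with $H'^n\geq\vol(H)/2$ and $\tau^i\,H'^{\,n-i}\cdot F\lesssim\vol(H)$;
\item[(c)] $K_\cF\cdot C\lesssim H\cdot C/\tau$ for every curve $C$ through a very general point along which $\cF$ is regular and $\mu_{\max}(\Omega_Z|_C)\leq0$.
\end{enumerate}
If $\Gm$ acts on $(Z,H)$, the fibration may be chosen invariant.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $H'$ be the moving part of a large multiple of $H$ on an equivariant resolution, divided by that multiple. We may assume that $H'^n\geq\vol(H)/2$ and $\tau(H')\geq\tau/2$. For $x$ very general, let $B_x(t)$ be the intersection of all effective $\Q$-divisors equivalent to $H'$ with multiplicity at least $t$ at $x$. Put
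$$\varepsilon_i=\inf\{t\mid\dim_xB_x(t)>n-i\}.$$
Then $\varepsilon_1=\tau(H')$ and $\varepsilon_n\leq\varepsilon(H')$. If $\varepsilon_i\leq8\varepsilon_{i+1}$ for all $i$, we are in the first case. Otherwise let $i$ be the first index with $\varepsilon_i>8\varepsilon_{i+1}$, and put $t=\varepsilon_i/4\asymp\tau$.

Let $F$ be a component of $B_x(t)$ through $x$ of dimension $n-i$. It is also a component of $B_x(3t)$. By the differentiation lemma \cite[Proposition 2.3]{EKL}, \cite[Lemma 1.3]{Nkm}, a divisor of multiplicity $3t$ at $x$ has multiplicity at least $2t$ along $F$. This gives (a). It also gives $B_y(t)\subseteq B_x(3t)$ for $y\in F$.

For $y\in F$ very general, $F$ is therefore the only component of $B_y(t)$ of dimension $n-i$ through $y$. So these components are the fibres of a rational fibration, which is invariant by uniqueness. Intersecting $i$ general divisors of multiplicity $3t$ at $x$ gives (b) by B\'ezout's inequality.

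\medskip
\emph{Step 2.} Let $N^*$ be the conormal sheaf of $\cF$. Filter the trivial bundle $H^0(mH')\otimes\OO_C$ first by the order along the leaf through $x\in C$, and then by the order at $x$ of the leading coefficient. The graded pieces embed into
$$\Sym^kN^*\otimes\Sym^l\cF^*\otimes\OO(mH)|_C.$$
Refine this by the Harder--Narasimhan filtrations of $N^*|_C$ and $\cF^*|_C$. Let $\mu_1,\dots,\mu_i\leq0$ and $\mu_{i+1},\dots,\mu_n$ be their slopes, listed with multiplicity.

At a very general $x\in C$, refine further to a valuation of rank $n$. Let $\Delta\subseteq\R_+^i\times\R_+^{n-i}$ be the Okounkov body of $H'$, and let $(b_j)$ be its barycentre. The degrees of the graded pieces add up to zero. Letting $m\to\infty$, we get
\begin{equation}\label{bary}
0\leq H\cdot C+\textstyle\sum b_j\mu_j.
\end{equation}

The first projection of $\Delta$ lies in $[0,\tau]^i$. The second lies in an Okounkov body of $H'|_F$, because $N^*$ is trivial along a general fibre once the fibration is resolved. By (b), the first projection has volume $\gtrsim\tau^i$. Convexity gives $b_j\gtrsim\tau$ for $j\leq i$.

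\medskip
\emph{Step 3.} It remains to absorb the terms with $j>i$. For these we have $\mu_j\leq-\deg N^*|_C$, since $\mu_{\max}(\Omega_Z|_C)\leq0$, and $b_j\leq\tau(H'|_F)$.

By \cite{AI}, the volume is comparable to the product of the numbers $\varepsilon_j$. Restricting divisors to $F$ gives $\varepsilon_j(H'|_F)\geq\varepsilon_{i+j}$, while (b) gives $\prod_j\varepsilon_j(H'|_F)\lesssim\prod_j\varepsilon_{i+j}$. Hence $\tau(H'|_F)\lesssim\varepsilon_{i+1}$.

All constants so far depend only on $n$ and on the bound for $\varepsilon_1/\varepsilon_i$. So in Step 1 we may replace the threshold $8$ at the index $i$ by a threshold $\Lambda_i\geq8$, chosen large in terms of $\Lambda_1,\dots,\Lambda_{i-1}$. Then $\sum_{j>i}b_j\leq\frac12\min_{j\leq i}b_j$, and \eqref{bary} gives $-\deg N^*|_C\lesssim H\cdot C/\tau$. Since $K_Z\cdot C\leq0$, this proves (c).
\end{proof}

\section{Excluding almost flat bundles}

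For a sheaf $\cV$ and a $\Q$-divisor $L$ on an $n$-fold, put
$$\theta_q(\cV,L)=\limsup_{m\to\infty}\frac{n!\,h^0\big(\Sym^{qm}\cV\otimes\OO(mL)\big)}{m^n\rk\Sym^{qm}\cV}.$$

\begin{pro}\label{flat}
Let $X'$ be a $\Q$-factorial Calabi-Yau variety birational to a non-fibred minimal one, and let $v\geq1$. There are constants $K,c,q>0$ with the following property. Let $L$ be a $\Q$-divisor with $1\leq\vol(L)\leq v$, such that no num-effective integral divisor $N\not\equiv0$ satisfies $N\leq KL$. Then:
\begin{enumerate}
\item[(i)] $\varepsilon(L)\geq c$;
\item[(ii)] $\|P\|_L\geq c$ for every integral divisor $P\not\equiv0$;
\item[(iii)] $\theta_q(\Omega_{X'},L)<1/2$.
\end{enumerate}
\end{pro}

\begin{proof}
Constants depend on $X'$ and $v$.

\medskip
\emph{Step 1.} Suppose that Lemma \ref{gap} gives a fibration for $L$. Applying part (c) to test curves gives $K_\cF\lesssim L$. For $K$ large this contradicts Lemma \ref{foliation}. So $\varepsilon(L)\asymp\tau(L)\asymp1$, which is (i).

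Fix a product cover of $X'$ as in \S\ref{ss:tensors}. The pullback of $L$ is a sum of classes from the factors. Each of them has $\varepsilon\asymp\tau\asymp\vol\asymp1$. Effective divisors on a factor can be pulled back to the product and pushed down to $X'$, so each factor inherits the hypothesis on $L$.

There is no abelian factor. Indeed, on an abelian variety there is a finite set of effective integral classes such that, up to automorphisms, every ample class is a nonnegative combination of them \cite{PS}. If the volume is $\gtrsim1$, then so is one of the coefficients, contrary to the hypothesis.

From now on $W$ is a small $\Q$-factorialisation of an irreducible factor, $n$ is its dimension and $L$ is the class on it. We work over $W_{\rm reg}$. The spaces of sections below are those of divisors on smooth compactifications by \cite[Lemma III.5.10]{Nak}, so Lemma \ref{gap} applies to them.

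\medskip
\emph{Step 2.} Let $V$ be either $\OO(-P)$ or $T_W$, and let $r$ be its rank. Let $R=\PS(V)$ be the bundle of lines, of dimension $e=n+r-1$. Let $\xi$ be the class of $\OO_R(1)$, and put $H_a=L+a\xi$. For a large number $q$, define $s$ by $s^e=q^{r-1}$, so that $q/s\to\infty$ as $q\to\infty$. Assume that
\begin{equation}\label{short}
H_{2q}\geq0,\qquad\vol(H_q)\gtrsim s^e,\qquad\tau(H_q)\lesssim s,
\end{equation}
and also that $\|P\|_L\leq1/2q$ if $V=\OO(-P)$. Then $(a/q)H_q\leq H_a\leq2H_q$ for $0\leq a\leq q$.

Let $Z=\PS(V_1\oplus V_2)$ over $W\times W$, where indices denote pullbacks, and let $H=L_1+L_2+\OO_Z(q)$. An open subset of $Z$ is a $\Gm$-torsor over $R\times R$, and
$$H^0(mH)=\bigoplus_{a+b=qm}H^0(mL+a\xi)\otimes H^0(mL+b\xi).$$
So $\vol(H)\gtrsim qs^{2e}$, and hence $\tau(H)/s\to\infty$.

We claim that $\varepsilon(H)\lesssim s$. Suppose that $H^0(mH)$ generates $k$-jets at a general point, where $k=\lfloor\Lambda sm\rfloor$ and $\Lambda$ is a large constant. Choose $\Gm$-eigenvectors $f_1,\dots,f_J$ which map to a basis of the $k$-jets, so $J\asymp k^{2e+1}$.

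Their Wronskian is the determinant of their derivatives of order at most $k$, with a logarithmic coordinate on $\Gm$. It is a nonzero eigenvector. So it descends to a section on $R\times R$ of $Jm(H_a\boxplus H_b)$, with $0\leq a,b\leq q$. Here we use that $K_R$ is zero or a negative multiple of $\xi$. Restricting to a general slice $\{y\}\times R$, we see that its order along the diagonal is $\lesssim Jms$.

Now embed $R$ diagonally in $Z$. Its conormal bundle is filtered by $\Omega_W$ and $V^*\otimes\OO_R(-1)$. Hence the number of conditions for vanishing to order $4k$ along $R$ is at most
$$\sum_{j+l<4k}h^0\big(W,\Sym^j\Omega_W\otimes\Sym^lV^*\otimes\Sym^{qm-l}V^*\otimes\OO(2mL)\big).$$
By Lemma \ref{count} this is $\lesssim k^{e+1}(sm)^e\asymp J/\Lambda$. After a linear change of basis, half of the $f_i$ therefore vanish to order $4k$ along $R$. The Wronskian then has order at least $3kJ/2$ along the diagonal. This is a contradiction for $\Lambda$ large, and the claim follows.

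\medskip
\emph{Step 3.} For $q$ large, Lemma \ref{gap} thus gives an invariant fibration of $Z$. Its fibres do not contain the $\Gm$-orbits. Otherwise an eigencomponent of the section in Lemma \ref{gap}(a) would give $\tau(H)\lesssim\tau(H_a)+\tau(H_b)\lesssim s$.

The tangent bundle of the torsor descends to an extension
$$0\to\OO\to\cA\to T_{R\times R}\to0.$$
The foliation descends to a saturated subsheaf $\cF'\neq0$ of $\cA$ with $\cF'\cap\OO=0$. Write $-\det\cF'=M_1\boxplus M_2$, with $M_i$ integral divisors on $W$; if $r>1$, this is meant modulo $\xi_1$ and $\xi_2$. We claim that
\begin{equation}\label{small}
M_1+M_2\lesssim L/\tau(H).
\end{equation}
Take a test curve $C$ for a class $B\boxplus B$ on $W\times W$. The bundle $V_1\oplus V_2$ is semistable on $C$. So its normalised tautological class $\xi_0$ is nef, with top power zero. Take general complete intersection curves in $Z|_C$ for ample classes tending to $\xi_0$. They satisfy the hypothesis of Lemma \ref{gap}(c), by the Euler sequence. Their $\xi_0$-degrees, divided by their degrees over $C$, tend to zero. This gives \eqref{small} on every test curve, as required.

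\medskip
\emph{Step 4.} We prove (ii) on $W$, which implies it on $X'$. Let $V=\OO(-P)$ with $\|P\|_L\leq1/2q$. Then \eqref{short} holds with $s=1$.

The saturated image $\cG$ of $\cF'$ in $T_{W\times W}$ is the foliation of a rational fibration. We have $M_1\boxplus M_2=K_\cG+G$ with $G$ effective. By Lemma \ref{foliation} the $M_i$ are num-effective, so they are numerically trivial by \eqref{small}. Hence $G=0$ and $K_\cG\equiv0$.

Thus $\cG$ is parallel, so it contains the tangent bundle of one factor, and it lifts to $\cA$. This lift gives a holomorphic connection on $\OO(P)$. Therefore $P\equiv0$.

\medskip
\emph{Step 5.} Let $V=T_W$. Fix $\eta>0$, on which constants may now depend, and suppose that $\theta_{2q}(\Omega_W,L)\geq\eta$ with $q$ large. The first two conditions in \eqref{short} then hold, and $\vol(H_q)\asymp s^e$ by Lemma \ref{count}.

We first make an observation. Let $\cF$ be a saturated subsheaf of $T_R$ whose determinant is numerically a multiple of $\xi$. Let $\cF_v$ be its vertical part, and let $\cF_h$ be its saturated image in the pullback of $T_W$. Then
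$$\det\cF=\det\cF_v+\det\cF_h-G$$
with $G$ effective. The Pl\"ucker coordinates of $\cF_v$ and $\cF_h$ and the equation of $G$ are twisted tensors on $W$. The three twists are pseudoeffective and add up to zero, so they are torsion. Hence $\cF_v$, $\cF_h$ and $G$ are parallel. As the holonomy is transitive on lines, $G=0$, and $\cF$ surjects onto $\cF_h$ in codimension one. The same argument applies to subsheaves of $\cA$.

Note also that the tautological line $\OO_R(-1)$ does not lift to $T_R$. A lift would be a holomorphic projective connection. Together with the volume form, it would give a holomorphic connection on $T_W$, contrary to \S\ref{ss:tensors}.

Suppose that Lemma \ref{gap} gives a fibration for $(R,H_q)$. As in Step 3, the component of $K_\cF$ coming from $W$ is $\lesssim L/s$. It is pseudoeffective, so it is numerically trivial by Step 4, and the observation applies. Now $\cF_v$ is an integrable distribution on $\PS^{n-1}$ invariant under $\mathrm{SL}$ or $\mathrm{Sp}$, so it is zero or everything.

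If $\cF_v=0$, then $\cF_h\neq0$ is stable under the parabolic subgroup fixing a line, so it contains $\OO_R(-1)$. This gives a forbidden lift. If $\cF_v$ is everything, then $\cF$ is vertical, as the holonomy is irreducible. In that case Lemmas \ref{count} and \ref{gap}(b) give
$$s^e\lesssim H'^{\,n-1}\cdot F\lesssim s^{e-n},$$
which is absurd. So there is no such fibration, and \eqref{short} holds.

Steps 2--4 now give $\cF'\subseteq\cA$ with $M_1\equiv M_2\equiv0$, and the observation applies again. In the vertical part of $\cA$, the only line stable under a Borel subgroup of the product of the two parabolic subgroups is $\OO$. Hence $\cF'_v=0$. Then $\cF'_h$ contains the tautological line of one factor, which again gives a forbidden lift.

We have shown that $\theta_q(\Omega_W,L)\to0$ as $q\to\infty$, uniformly in $L$. These numbers are bounded by Lemma \ref{count}. The K\"unneth formula on the product cover now gives (iii).
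\end{proof}

\section{A logarithmic model}

Let $X$, $D$, $A$ and $\nu$ be as in Theorem \ref{B}. Put $d=n-\nu$ and $f(B)=D^\nu\cdot B^d$, so that
$$(D+tB)^n=\tbinom n\nu f(B)\,t^d+O(t^{d+1}).$$
Let $U\subseteq N^1(X)_\R$ be the smallest rational subspace containing $D$. Curve classes are rational, so \emph{every curve orthogonal to $D$ is orthogonal to $U$}.

\begin{lem}\label{interval}
Let $u\in U$. Let $I$ be the open interval of those $s$ for which $A+su+\lambda D$ is ample for $\lambda\gg0$. Then $f(A+su)$ vanishes at each finite endpoint of $I$.
\end{lem}

\begin{proof}
Suppose that it is positive at an endpoint $s_0$. Take $s\in I$ close to $s_0$, and apply \eqref{siu} to $D+t(A+su)$ and $D+tA$ with $t$ small. We find $s_1$ beyond $s_0$ such that $B=(1-\eta)A+s_1u+\lambda D$ is big, for some $\lambda$ and some $0<\eta<1$.

Since $K_X\equiv0$ and $B$ is big, the Cone theorem leaves finitely many $B$-negative extremal rays. On a ray orthogonal to $D$, the class $B$ agrees with $(1-\eta)A$. So $D$ is positive on all $B$-negative rays, and $B+\lambda'D$ is nef for $\lambda'\gg0$. Hence $s_1\in I$, a contradiction.
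\end{proof}

Consider the prime divisors $E$ with $E\cdot D^\nu\cdot A^{d-1}=0$, that is, with $\nu(D|_E)<\nu$. Any finite sum of them is not big, so it has Iitaka dimension zero. By (M1), an MMP contracts exactly its components, which are thus linearly independent. So there are finitely many such $E$. Let $\Sigma$ be their sum, and let $\pi\colon X\dashrightarrow X'$ be its contraction. A prime denotes the pushforward of a class to $X'$.

\begin{lem}\label{ratio}
There is a constant $v_0$ such that for every ample $B\in A+U$,
$$\vol(D'+tB')\leq v_0\,(D+tB)^n\qquad\text{for }0<t\ll1.$$
\end{lem}

\begin{proof}
Put $L=D+tB$. We have $\pi^*L'=L+N(L)$, where $N(L)\geq0$ is supported on $\Sigma$ and depends linearly on $L$. The positive part of the Nakayama--Zariski decomposition of $\pi^*L'$ is $L+G_t$, with $0\leq G_t\leq N(L)$. Let $G$ be any limit of the $G_t$ as $t\to0$. Then $D+G$ lies in the closed movable cone.

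For any ample $B_1\in A+U$, put $S=D^{\nu-1}\cdot B_1^{d-1}$. Then $D^2\cdot S=D\cdot G\cdot S=0$ and $G^2\cdot S\geq0$. By the Hodge index theorem, $G\cdot S=\lambda(B_1)\,D\cdot S$ as curve classes. Differentiating
$$G\cdot D^{\nu-1}\cdot B_1^d=\lambda(B_1)f(B_1)$$
shows that $\lambda$ is constant. So $\lambda\leq N(D)\cdot D^{\nu-1}\cdot A^d/f(A)$, a bound independent of $B$.

Along the chosen sequence, $\lim G_t\cdot L^{n-1}/L^n\leq\lambda$. The Khovanskii--Teissier inequality gives $\limsup\vol(L+G_t)/L^n\leq(1+\lambda)^n$.
\end{proof}

Outside codimension three, a $\Q$-factorial dlt pair $(Y,\Gamma)$ with $\Gamma$ reduced is an orbifold with normal crossing boundary. Bundles and Chern classes on $Y$ are taken in the orbifold sense.

\begin{lem}\label{model}
Let $0<\alpha<1$, and let $U_\alpha$ be the set of $u\in U$ with $(1-\alpha)A+u$ ample. There are a $\Q$-factorial dlt pair $(Y,\Gamma)$ with $\Gamma$ reduced, and an ample class $B$ on $Y$, with the following properties.
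\begin{enumerate}
\item[(a)] $Y$ contains $X\setminus\Sigma$, and $\Gamma$ is the divisorial part of the complement. The class $K_Y+\Gamma$ is represented by an effective divisor supported on $\Gamma$.
\item[(b)] Each $u\in U$ gives a class on $Y$ with the same pullback to a common model. If $u\in U_\alpha$, then $B_u=B+u+\lambda D$ is ample for $\lambda\gg0$.
\item[(c)] $B'\leq(1+\alpha)A'+\lambda D'$ for $\lambda\gg0$. On a given compact subset of $U_\alpha$, the ratio $f(B_u)/f(A+u)$ lies in $[1/2,2]$.
\item[(d)] Let $L$ be $D+tB_u$, scaled to volume one. Then $(K_Y+\Gamma)^i\cdot L^{n-i}\to0$ as $t\to0$, for $i=1,2$.
\item[(e)] Put $\cV=\Omega_Y(\log\Gamma)$. For each component $\Gamma_i$, and with respect to the curve class $C=\Gamma_i\cdot L^{n-2}$, we have $\mu_{\min}(\cV|_{\Gamma_i})\geq-o(1)\,L\cdot C$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $(X_1,\Gamma_1)$ be a dlt modification of $(X,\Sigma)$ \cite[Theorem 10.4]{Fuj}. Choose an exceptional divisor $F$ with $\alpha A-F$ ample. For $\delta>0$, run a $(K_{X_1}+\Gamma_1+\delta(A-F))$-MMP which uses only rays orthogonal to $D$. The pair is equivalent to a klt pair with big boundary, so this stops by (M2).

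Continue with smaller and smaller $\delta$. After some value of $\delta$ only flips occur, and we let $(Y,\Gamma)$ be the model for that value. No curve meeting $X\setminus\Sigma$ is ever negative, which gives (a).

For $u\in U_\alpha$, the same steps form an MMP for $K_{X_1}+\Gamma_1+\delta(A+u-F)$. On $Y$ this class has finitely many negative extremal rays, and $D$ is positive on all of them. So it becomes nef after adding a multiple of $D$. Put
$$B=(K_Y+\Gamma)/\delta+(A-F)_Y+\lambda_0D+\eta H,$$
with $H$ ample, $\lambda_0$ large and $\eta>0$ small. This gives (b). For $\eta=0$, the classes $B$ and $A+\lambda_0D$ differ on a common model by a divisor lying over $\Sigma$, which is annihilated by $D^\nu$. This gives (c).

\medskip
\emph{Step 2.} Only flips occur for smaller $\delta$. So for every $\delta'>0$ there is $\lambda$ such that $K_Y+\Gamma+\delta'H+\lambda D$ is movable. In particular,
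\begin{equation}\label{psef}
(K_Y+\Gamma+\delta'H+\lambda D)|_{\Gamma_i}\quad\text{is pseudoeffective}.
\end{equation}
Put $S=D^{\nu-1}\cdot B_u^{d-1}$. Since $D^\nu\cdot\Gamma_i\equiv0$, letting $\delta'\to0$ gives $(K_Y+\Gamma)^2\cdot S\geq0$. The Hodge index theorem gives the reverse inequality. Hence $(K_Y+\Gamma)^i\cdot(D+tB_u)^{n-i}=O(t^d)$ for $i=1,2$, which is (d).

Let $\nu_i=\nu(D|_{\Gamma_i})\leq n-2$. Up to a positive factor,
\begin{equation}\label{expansion}
C=C_0+tC_1+t^2C_2+\cdots,\qquad C_0=\Gamma_i\cdot D^{\nu_i}\cdot B_u^{n-2-\nu_i}.
\end{equation}
The $C_j$ are fixed products of nef classes on $\Gamma_i$, and $D\cdot C_0=0$.

The bundle $\cV|_{\Gamma_i}$ is an extension of $\OO$ by the orbifold cotangent bundle of $(\Gamma_i,\mathrm{Diff})$. By Campana--P\u aun \cite{CP15}, the orbifold cotangent bundle of a log canonical pair with pseudoeffective log canonical class is generically nef. Apply this after adding to the boundary a general divisor whose class is close to $\delta'H+\lambda D$, using \eqref{psef}. Letting $\delta'\to0$, we find that all quotients of $\cV|_{\Gamma_i}$ have nonnegative degree on $C_0$.

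Their degrees on the other $C_j$ are bounded below. So $\mu_{\min}\gtrsim-t\,B_u\cdot C$. Since $L\cdot C\gtrsim t^{\nu/n}B_u\cdot C$, this gives (e).
\end{proof}

\section{Restriction to surfaces}

Let $(Y,\Gamma)$ be a $\Q$-factorial dlt pair of dimension $n\geq3$ with $\Gamma$ reduced. Let $L$ be an ample $\Q$-divisor with $1\leq L^n\leq2$. Let $S$ be the orbifold surface cut out by $n-2$ very general members of $|k_0L|$, with $k_0\gg0$. We divide all intersection numbers on $S$ by $k_0^{n-2}$.

Call a bundle or a $\Q$-divisor \emph{$\delta$-flat} if its Harder--Narasimhan slopes, $c_1^2\cdot L^{n-2}$ and $c_2\cdot L^{n-2}$ all have absolute value at most $\delta$. We write $\cW\langle aL\rangle$ for a $\Q$-twist.

\begin{lem}\label{lefschetz}
Given $n,r,a,q$, there is $\delta>0$ with the following property. If $\cW$ is $\delta$-flat of rank $r$ and $\cW^*\langle aL\rangle$ is nef on $S$, then $\theta_q(\cW,L)\geq1/2$.
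\end{lem}

\begin{proof}
The function $\chi_1=h^0-h^1$ is superadditive in short exact sequences. It vanishes on very negative twists of reflexive sheaves in dimension at least two. Put $\cG=\Sym^{qm}\cW$. Restricting $n-2$ times gives
$$h^0\big(Y,\cG(mL)\big)\geq\sum_{j\geq0}\binom{j+n-3}{n-3}\,\chi_1\big(S,\cG((m-jk_0)L)\big).$$
Write $m-jk_0=xm$. If $x<-aq-1$, then $h^1=0$ for $m\gg0$, by Serre duality and Fujita's vanishing theorem.

For the remaining $x$, divide by $k_0^{n-2}L^nm^2\rk\cG$ and let $m\to\infty$. Riemann--Roch gives $\chi=x^2/2+O(\delta)$. Serre duality and Lemma \ref{count} give $h^2\leq(-x)_+^2/2+O(\delta)$. So $\chi_1\geq x_+^2/2-O(\delta)$. The lemma follows from
\[\int_0^1\frac{(1-x)^{n-3}}{(n-3)!}\cdot\frac{x^2}2\,dx=\frac1{n!}.\qedhere\]
\end{proof}

\begin{lem}\label{nef}
Given $n$ and $c>0$, there are $a,\delta>0$ with the following property. Put $\cV=\Omega_Y(\log\Gamma)$, and assume that:
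\begin{enumerate}
\item[(1)] $\varepsilon(L)\geq c$;
\item[(2)] $K_Y+\Gamma$ is $\delta$-flat and is represented by an effective divisor supported on $\Gamma$;
\item[(3)] $\cV\langle L\rangle$ is nef on every curve $\Gamma_i\cap S$;
\item[(4)] $E\cdot L^{n-1}\geq1/\delta$ for every prime divisor $E\not\subseteq\Gamma$.
\end{enumerate}
Then $\cV\langle aL\rangle$ is nef on $S$. Moreover, $-E^2\cdot L^{n-2}\leq aE\cdot L^{n-1}$ for every prime divisor $E\not\subseteq\Gamma$.
\end{lem}

\begin{proof}
\emph{Step 1.} By (2) and (3), the class $K_Y+\Gamma+nL$ is nef on $S$. So $L-(K_Y+\Gamma)$ is big by Lemma \ref{lefschetz}. By \cite{CP15}, the slopes of $\cV$ lie in $[0,\delta]$.

Put $\beta=1/(10n)$. Choose $\eta=\eta(n)>0$ with the following property for large $k$: given any point of $\PS^{n-1}$, every space of forms of degree $k$ of relative codimension at most $2\eta$ contains a form of multiplicity at most $\beta k$ at that point.

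Choose a subspace $V_0\subseteq H^0(m_2L)$ which maps isomorphically onto the $k_1$-jets at a general point, where $k_1=\lfloor cm_2/2\rfloor$. Then $H^0(m_1L)\otimes V_0$ injects into the sections of $\OO(m_1L)\otimes J^{k_1}(m_2L)$. With $m=m_1+m_2$, we get
$$\sum_{k\leq k_1}h^0\big(\Sym^k\cV\otimes\OO(mL)\big)\geq h^0(m_1L)\sum_{k\leq k_1}\rk\Sym^k\cV.$$
Take $m_1/m_2$ to be a large constant and apply Lemma \ref{count}. We find $k\asymp m$ such that global sections generate a subsheaf $\cG\subseteq\Sym^k\cV\otimes\OO(mL)$ of relative corank at most $\eta$.

The sheaf $\cG$ has nonnegative degree, and its saturation has slope $\lesssim m$. So along a prime divisor $E$, its colength in the saturation is $\lesssim m\rk\cG/(E\cdot L^{n-1})$. Let $z$ be a local equation of $E$. By the theory of elementary divisors there is $b_0\asymp k/(E\cdot L^{n-1})$ such that the restrictions $\sigma|_E$, with $z^{b_0}\sigma\in\cG$, form a subspace of relative codimension at most $2\eta$.

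\medskip
\emph{Step 2.} Let $C\subseteq S$ be a curve not contained in $\Gamma$. Let $\widetilde C$ be its strict transform after blowing up its singular points repeatedly, until it is smooth. Put
$$l=L\cdot C,\qquad g=(K_Y+\Gamma)\cdot C\geq0,\qquad w=\max\{0,-\mu_{\min}(\cV|_{\widetilde C})\}.$$
We must show that $w\lesssim l$, so assume $w>0$. Let $Q$ be the minimal destabilising quotient of $\cV|_{\widetilde C}$, with kernel $Q'$. Then $\mu_{\max}(Q')\leq g+(n-1)w$.

Suppose that a global section has a nonzero leading term in
$$\Sym^iQ'\otimes\Sym^{k-i}Q\otimes\OO(mL-b\widetilde C),\qquad i\leq2\beta k.$$
This bundle has $\mu_{\max}\geq0$, and therefore
\begin{equation}\label{w}
w\lesssim l+g+(b/k)\,(-\widetilde C^2)_+.
\end{equation}
Suppose that $C$ lies neither in the locus where the rank of the evaluation map drops, nor in the stable base locus of $L-(K_Y+\Gamma)$. Then we may take $b=0$, and $g\leq l$. So $w\lesssim l$.

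\medskip
\emph{Step 3.} Both loci are independent of $S$. So it remains to treat $C=E\cap S$ for a prime divisor $E\not\subseteq\Gamma$. Here $l\geq1/\delta$.

Give $Q'$ the weight $1$ and $z$ the weight $\beta k/b_0\asymp l$. The latter exceeds $1$, so this filtration does not depend on an extension of $Q'$ off $\widetilde C$. By Step 1, some local section of $\cG$ has weight at most $2\beta k$. Hence so does some global section. Thus \eqref{w} holds with $b/k\lesssim1/l$.

Let $\gamma\geq0$ be the degree on $C$ of the conductor of $E$. Then $\gamma=\sum m_j(m_j-1)$, where the $m_j\geq2$ are the multiplicities of the infinitely near singular points of $C$, counted in the orbifold sense. Hence $\widetilde C^2\geq C^2-2\gamma$.

The map from $\cV$ to the logarithmic cotangent sheaf of the normalisation of $E$ is generically surjective. By adjunction,
\begin{equation}\label{adj}
g+C^2-\gamma\geq-(n-1)w.
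\end{equation}
The Hodge index theorem and (2) give $C^2\leq l^2$ and $g\lesssim\sqrt\delta\,(l+\sqrt{l^2-C^2})$. Together with \eqref{adj}, these imply
$$g\lesssim\sqrt\delta\,(l+w)\qquad\text{and}\qquad-\widetilde C^2\lesssim l^2+w.$$
Now \eqref{w} reads $w\lesssim l+(\sqrt\delta+1/l)w$. So $w\lesssim l$ for $\delta$ small. Finally, \eqref{adj} gives $-C^2\lesssim l$.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that the theorem fails. Then there is a sequence $t\to0$ along which the least value of $\deg_{D+tA}N$ tends to infinity. Here $N$ runs over the num-effective integral divisors with $N\cdot D^\nu\cdot A^{d-1}>0$. From now on $t$ belongs to this sequence.

\medskip
\emph{Step 1.} Fix $\alpha$, a model $(Y,\Gamma)$ from Lemma \ref{model}, and $u$ in the compact set of part (c) of that lemma. Let $L$ be $D+tB_u$, scaled to volume one. For each $t$ we tacitly replace $L$ by a sufficiently close rational class with $L^n\geq1$. We check that the earlier results apply for $t$ small.

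By Lemmas \ref{ratio} and \ref{model}(c) we have $1\leq\vol(L')\leq v$, where $v$ is independent of $\alpha$ and $u$.

Let $N'\not\equiv0$ be a num-effective integral divisor on $X'$ with $N'\leq KL'$. Rounding up the coefficients of $\pi^*N'$ along $\Sigma$ gives a divisor $N$ as above. Each component $E$ of $\Sigma$ satisfies $E\cdot(D+tA)^{n-1}=O(t^d)$, so $\deg_{D+tA}N$ is bounded. This is impossible for $t$ small. So Proposition \ref{flat} applies to $L'$.

Every Fujita approximation $H'$ of $L'$ has $H'\cdot L^{n-1}\leq v$, so $H'\leq nvL$ by \eqref{siu}. Hence $\varepsilon(L)\geq c/nv$.

On the normalised graph of $X\dashrightarrow Y$, the stable base locus of $kB_u-A$ is disjoint from $X\setminus\Sigma$ for $k\gg0$. So $\deg_{D+tA}E\lesssim E\cdot L^{n-1}$, uniformly in the prime divisors $E\not\subseteq\Gamma$. Together with Lemma \ref{model}(d),(e) and the Mehta--Ramanathan theorem, this verifies the hypotheses of Lemma \ref{nef}.

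\medskip
\emph{Step 2.} We claim that there are constants $c_0,C_0>0$, independent of $\alpha$ and $u$, such that for $t$ small
\begin{equation}\label{twosided}
c_0\leq|c_2(\cV)\cdot L^{n-2}|\leq C_0.
\end{equation}
The upper bound holds because $\cV\langle aL\rangle$ is nef on $S$.

For the lower bound, put $\cW=\cV\otimes\OO(-K_Y-\Gamma)$. Its dual is $\bigwedge^{n-1}\cV$, which is nef on $S$ after twisting by $(n-1)aL$. If $|c_2(\cV)\cdot L^{n-2}|$ were small, Lemma \ref{lefschetz} would give $\theta_q(\cW,L)\geq1/2$. Restricting sections to $X\setminus\Sigma$, we would get $\theta_q(\Omega_{X'},L')\geq1/2$. This contradicts Proposition \ref{flat}(iii).

\medskip
\emph{Step 3.} By \eqref{twosided}, the polynomial $c_2(\cV)\cdot(D+tB_u)^{n-2}$ vanishes at $t=0$ to order $d(n-2)/n$. This must be an integer, and $0<d<n$. Therefore
$$n=2d=2\nu.$$

Now let $u\in U$ be arbitrary, and let $I$ be as in Lemma \ref{interval}. For a compact interval $J\subseteq I$, there are $\alpha$ and $\lambda$ with $su+\lambda D\in U_\alpha$ for all $s\in J$. Apply \eqref{twosided} to these classes and take the coefficient of $t^{d-1}$. We obtain a polynomial $p_J$ of degree at most $d-1$ with
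$$|p_J(s)|\asymp f(A+su)^{(d-1)/d}\qquad\text{for }s\in J.$$
The constants do not depend on $J$. A limit of the $p_J$ therefore satisfies the same estimate on all of $I$.

At a finite endpoint of $I$, the polynomial $f(A+su)$ vanishes to some order $1\leq k\leq d$, by Lemma \ref{interval}. Then $k(d-1)/d$ is an integer, so $k=d$. If $I=\R$, the positive concave function $f(A+su)^{1/d}$ is constant. In both cases
\begin{equation}\label{linear}
f(A+su)=f(A)\big(1+s\varphi(u)\big)^d\quad\text{and}\quad I=\{s\mid1+s\varphi(u)>0\},
\end{equation}
where $\varphi(u)=u\cdot D^\nu\cdot A^{d-1}/f(A)$.

\medskip
\emph{Step 4.} Take $\alpha=1/2$ and $u=0$ in Step 1, so that $L$ is comparable to $t^{-1/2}D+t^{1/2}B$. Write
$$U=\R D\oplus U_1\oplus\R u_0,\qquad\ker\varphi=\R D\oplus U_1,\qquad\varphi(u_0)=1,$$
and omit $u_0$ if $\varphi=0$. Since $D'\not\equiv0$, we may choose $U_1$ to contain the kernel of $\pi_*|_U$. Consider the box
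$$\mathcal B_t=\{xD+z+yu_0\mid z\in U_1,\ |x|\leq t^{-1/2},\ |z|\leq1,\ |y|\leq t^{1/2}\}.$$
We claim that $\|M\|_L\lesssim1$ for $M\in\mathcal B_t$.

Let $z\in U_1$. By \eqref{linear} and Lemma \ref{model}(b), for every $s\in\R$ the class $B+sz+\lambda D$ is ample for $\lambda\gg0$. This has two consequences.

First, $f(B+sz)$ is constant in $s$, by concavity. Expanding in $t$, we find that $M\cdot L^{n-1}$ and $M^2\cdot L^{n-2}$ are bounded on $\mathcal B_t$. The Hodge index theorem and Lemma \ref{nef} then give $|M\cdot C|\lesssim L\cdot C$ for $C=E\cap S$ with $E\not\subseteq\Gamma$.

Second, $z\cdot C_0=0$ in \eqref{expansion}. So the same bound holds for $C=\Gamma_i\cap S$.

Suppose now that $\sigma=\|M\|_L\to\infty$ for some classes $M\in\mathcal B_t$. We may approximate $M/\sigma$ by a rational class. The classes $2L\pm M/\sigma$ are big. They are nonnegative on the curves which their base loci cut on $S$, so they are nef on $S$. Also $M/\sigma$ is $\delta$-flat with $\delta\to0$. By Lemma \ref{lefschetz}, the classes $L\pm2M/\sigma$ are big. This contradicts the definition of $\sigma$ and proves the claim.

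\medskip
\emph{Step 5.} Equip $U'=\pi_*U$ with the norm $\|\cdot\|_{L'}$ and with its lattice of integral classes. By Step 4, the unit ball has volume $\gtrsim1$, and even $\gtrsim t^{-1/2}$ if $\varphi=0$. By Proposition \ref{flat}(ii), nonzero lattice vectors have norm $\gtrsim1$. Minkowski's theorems show that $\varphi\neq0$ and that the lattice has bounded covering radius.

Fix a large $s$. By \eqref{linear}, the class $D+t(A+su_0)$ is ample on $X$ for $t$ small. By \eqref{siu} it dominates $4tA$. Hence $D+tsu_0\gtrsim D+tA$. So the class $t^{-1/2}D'+t^{1/2}su_0'\in U'$ has bounded norm and is $\gtrsim L'$.

A lattice point near a large fixed multiple of this class is big and has bounded norm. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{Step 1.} Let $D\not\equiv0$ be nef and not big, and let $A$ be an ample Cartier divisor. Let $L_t$ be $D+tA$, scaled to volume one, and let $N_t$ be as in Theorem \ref{B}.

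If $N_t$ is not big, its class is a nonnegative combination of linearly independent non-big prime divisors. There are finitely many of these, so the denominators are bounded. Hence $N_t\cdot D^\nu\cdot A^{d-1}\gtrsim1$, and $\deg_{L_t}N_t\gtrsim t^{-\nu/n}$. Therefore $N_t$ is big for $t$ small.

Let $M_t$ be the moving part of the birational system $|m_0N_t|$ from (M3). It has bounded $L_t$-degree and volume at least one. Apply \eqref{siu} twice on a resolution of its base locus. We get first $M_t\lesssim L_t$, and then $L_t\lesssim M_t$.

By Lemma \ref{bounded}, there are $g_t\in\Bir(X)$ such that the classes $g_t^*L_t$ stay in a compact subset of the big cone. This subset meets the ample cones of finitely many marked minimal models. So along a sequence $t_j\to0$, the cones $g_{t_j}^*\Nef(X)$ coincide. The maps $h_j=g_{t_j}\circ g_{t_1}^{-1}$ preserve the ample cone, and thus they are automorphisms. The classes $h_j^*L_{t_j}$ are bounded, and $D\lesssim t_j^{d/n}L_{t_j}$. Hence $h_j^*D\to0$.

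\medskip
\emph{Step 2.} Consider the closed cone
$$\Pi=\{x\in\Nef(X)\mid x\cdot A^{n-1}\leq h^*x\cdot A^{n-1}\text{ for all }h\in\Aut(X)\}.$$
By Step 1, its nonzero elements are big. Inside the big cone, $\Nef(X)$ is locally rational polyhedral. So $\Pi$ lies in a rational polyhedral cone generated by nef and big classes.

On the orbit of a big class the degree attains its minimum. So the translates of $\Pi$ cover all nef and big classes. A nonzero nef class which is rational is big, by Step 1. So is one which is effective, by (M1) and because $X$ is non-fibred. A rational polyhedral fundamental domain now exists by \cite[Proposition 4.1 and Application 4.14]{Loo}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Contractions correspond to faces of the nef effective cone. So (i) follows from Theorem \ref{A} and the Basepoint free theorem.

For (ii), let $T_1$ and $T_2$ be closed positive currents in $D$. Write $T_1-T_2=dd^c\psi$, where $\psi$ has mean zero for the Calabi-Yau measure $\mu$. This measure is invariant under automorphisms. The Green function estimate for a fixed K\"ahler metric gives
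$$\|\psi\|_{L^1(\mu)}=\|\psi\circ h_j\|_{L^1(\mu)}\lesssim h_j^*D\cdot A^{n-1}\longrightarrow0.$$
So $T_1=T_2$. The last claim follows from weak compactness.
\end{proof}

\end{document}
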